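\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{keythm}{Key Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\renewcommand{\O}{\mathcal O}
\newcommand{\bC}{\mathbb C}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fq}{\mathfrak q}
\newcommand{\oY}{\overline Y}
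\newcommand{\oE}{\overline E}
\newcommand{\myR}{\mathbf R}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\fpt}{fpt}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Torsion-freeness for cokernels of Frobenius and applications to $F$-injective type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Koll\'ar's torsion-freeness theorem holds for the cokernel of the Cartier operator on $R^j\pi_*\omega_Y(E)$ after reduction modulo every large prime. It follows that the non-$F$-injective loci of the reductions of a complex scheme are unions of reductions of finitely many fixed subvarieties. In particular dense $F$-injective type is an open condition, which answers a question of Ma, Schwede and Shimomoto. We also show that for large $p$, and all exponents at once, the associated primes of test ideals come from the strata of a log resolution. Thus the $F$-pure threshold is constant along a stratification independent of $p$. No ordinarity hypothesis is used.
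\end{abstract}

\section{Introduction}

A complex variety has rational singularities exactly when its reductions modulo large primes are $F$-rational \cite{Smi97,Har98,MS97}. For Du~Bois singularities the picture is arithmetic. Dense $F$-injective type implies Du~Bois \cite{Sch09}, and the converse is equivalent to the weak ordinarity conjecture \cite{MuS11,BST17}. See \cite{FT13} for isolated log canonical singularities, and \cite{DW26} for recent work on $F$-nilpotence.

When the singularities are not isolated, one must ask not only for which $p$ the reduction fails to be $F$-injective, but also where. In a family of cones over elliptic curves, the bad fibers are the supersingular ones, and they move with $p$. Ma, Schwede and Shimomoto met this difficulty when they proved that dense $F$-injective type deforms for local rings. They could not control the $F$-injective locus as $p$ varies, and left open whether dense $F$-injective type is an open property \cite[Section 5]{MSS}. We show that on a fixed variety the bad locus cannot move. The reason is the following result. ``General $s$'' refers to reduction modulo all large primes, see Section~\ref{sec.reduction}.

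\begin{keythm}[Corollary~\ref{cor.key}]
Let $\pi\colon Y\to X$ be a projective morphism of complex varieties, with $Y$ smooth and $E\subseteq Y$ a reduced simple normal crossing divisor. Let $J$ be a coherent subsheaf of $G=R^j\pi_*\omega_Y(E)$, and let $C$ be the Cartier operator. Then for general $s$ and all $e\geq1$, every associated point of
\[
G_s/C^e(J_s)
\]
is the generic point of $\pi(S)_s$ for some stratum $S$ of $(Y,E)$.
\end{keythm}

Two classical theorems are special cases. For $J=0$ this is Koll\'ar's torsion-freeness theorem in the form of Ambro and Fujino, which we use in the proof. For $E=0$ and $\pi$ birational it gives the theorem of Hara and Mehta--Srinivas that rational singularities have $F$-rational type. For $J=G$ it says that $C$ is surjective as soon as it is surjective at the generic points of the $\pi(S)$. Combining the general form of the Key Theorem with the injectivity lemma of \cite{MSS} gives our first application.

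\begin{thmA}[Theorem~\ref{thm.locus}]
Let $X$ be a scheme of finite type over $\bC$. There are closed subvarieties $Z_1,\dots,Z_b\subseteq X$ such that, for general $s$, the non-$F$-injective locus of $X_s$ is a union of some of the $(Z_i)_s$.
\end{thmA}

The $Z_i$ can be read off from an embedded resolution. We do not assume that $X$ is reduced, Cohen--Macaulay or $\mathbb Q$-Gorenstein. Theorem A settles the question of \cite{MSS} and globalizes their deformation theorem.

\begin{thmB}[Corollaries~\ref{cor.open} and \ref{cor.deform}]
Let $X$ be of finite type over $\bC$. If $\O_{X,x}$ has dense $F$-injective type, then so does an open neighborhood of $x$. If an effective Cartier divisor $H\subseteq X$ has dense $F$-injective type, then so does an open neighborhood of $H$.
\end{thmB}

By contrast, $F$-injectivity does not deform in fixed characteristic \cite{SS26}.

Our last application concerns test ideals. For a fixed exponent $\lambda$, the test ideal $\tau(\fa_s^\lambda)$ is the reduction of the multiplier ideal for general $s$ \cite{HY03}. When $\lambda$ varies with $s$ this is false, and equality for all $\lambda$ is only conjectured for a dense set of $s$ \cite{MuS11}. Nevertheless the following holds for all general $s$.

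\begin{thmC}[Theorem~\ref{thm.test} and Corollary~\ref{cor.fpt}]
Let $\fa\neq0$ be an ideal sheaf on a smooth complex variety $X$, let $\pi\colon Y\to X$ be a log resolution, and let $E$ be the reduced divisor of $\fa\O_Y$. For general $s$ and every $\lambda\geq0$, each associated point of $\O_{X_s}/\tau(\fa_s^\lambda)$ is the generic point of $\pi(S)_s$ for a stratum $S$ of $(Y,E)$. In particular $x\mapsto\fpt_x(\fa_s)$ is constant along the reduction of one fixed stratification of $X$.
\end{thmC}

We do not prove the weak ordinarity conjecture. What happens at the generic points of the $\pi(S)$ remains an arithmetic question. Our bounds on $p$ are not effective.

To prove the Key Theorem we fiber $Y$ over a curve and recover the image of $C$ from a horizontal subbundle of a Gauss--Manin connection. This subbundle is defined over an ultraproduct of characteristic zero, so it has degree zero. Katz's $p$-curvature formula and the semistability of Higgs bundles then leave no room for torsion.

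The passage from horizontal subbundles to Higgs subsheaves, and the comparison of their degrees, are familiar from \cite{OV07} and \cite[Section 7]{SZZ}. Ogus used the Gauss--Manin connection to study the vanishing of Hasse invariants \cite{Ogu01}, and Das and Schwede related such loci to $F$-adjunction \cite{DS17}. The degree bounds and nonstandard methods we use have precedents in \cite{BMS08,BMS09}.

\section{Preliminaries}

\subsection{Strata and centers}
An \emph{snc pair} $(Y,E)$ consists of a smooth equidimensional scheme and a reduced simple normal crossing divisor. Its \emph{strata} are the components of $Y$ and the components of intersections of components of $E$. Given a projective morphism $\pi\colon Y\to X$, a \emph{center} is the image of a stratum. We identify a center with its generic point.

\begin{theorem}[{\cite{Kol86}, \cite[Theorem 3.2]{Amb03}, \cite[Theorem 6.3]{Fuj11}}]\label{thm.kollar}
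In characteristic zero, every associated point of $R^j\pi_*\omega_Y(E)$ is a center.
\end{theorem}

\subsection{Reduction to characteristic $p>0$}\label{sec.reduction}
Given finitely many objects of finite type over $\bC$, choose models over a sufficiently large finitely generated $\mathbb Z$-algebra $A\subseteq\bC$. For a closed point $s\in\Spec A$, let $k_s$ be an algebraic closure of its residue field and let $p$ be its characteristic. A subscript $s$ denotes base change to $k_s$. Passing from the finite residue field to $k_s$ does not affect $F$-injectivity and commutes with forming test ideals.

A statement holds for \emph{general} $s$ if it holds at all closed points of a dense open set. A scheme $X$ has \emph{dense $F$-injective type} if $X_s$ is $F$-injective for a Zariski dense set of $s$. For a local ring $\O_{X,x}$ one asks this only at the generic point of $\overline{\{x\}}_s$.

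\begin{setting}\label{set.ultra}
Let $\mathcal U$ be an ultrafilter on the set of closed points of $\Spec A$ that contains every dense open set. \emph{Almost all} $s$ means all $s$ in some member of $\mathcal U$. Every Zariski dense set belongs to such an ultrafilter. So a statement holds for general $s$ once it holds for almost all $s$ for every $\mathcal U$.

The field $K=\prod_sk_s/\mathcal U$ contains $A$. It is algebraically closed, of characteristic zero and of the cardinality of the continuum. Hence it is abstractly isomorphic to $\bC$, and Hodge theory applies over $K$.

An object of finite type over $K$ is defined over a finitely generated $A$-algebra $A'\subseteq K$. This inclusion is induced by maps $A'\to k_s$, and a given nonzero element of $A'$ has nonzero image for almost all $s$. The object therefore has reductions, well defined for almost all $s$, and any property that spreads out holds for almost all of them. We use this without comment for coherent cohomology, exact sequences and associated primes \cite[\S9]{EGA}.
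\end{setting}

\begin{definition}
Let $M$ be a finitely generated module over a $K$-algebra of finite type. A family of submodules of the $M_s$ is \emph{bounded} if, for almost all $s$, it is the reduction of one submodule $N\subseteq M$. We call $N$ its \emph{limit}.
\end{definition}

Any family of subspaces of the reductions of a finite dimensional $K$-vector space is bounded, since its ultraproduct is a subspace.

\subsection{The Cartier operator}
For an snc pair in characteristic $p$, the dual of the $e$-th Frobenius is the iterated Cartier operator
\[
C^e\colon F^e_*\omega_Y(\nu E)\to\omega_Y(E),\qquad \nu\leq q=p^e.
\]
It satisfies $C^e(a^qu)=aC^e(u)$ and commutes with \'etale pullback and trace. We use the same letter for the induced maps on cohomology.

\begin{setting}\label{set.main}
Work over $K$. Let $X=\Spec R$ be of finite type, let $(Y,E)$ be an snc pair, and let $\pi\colon Y\to X$ be projective. Fix $j\geq0$ and put $G_\nu=H^j(Y,\omega_Y(\nu E))$ for $\nu\geq1$, and $G=G_1$.

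Choose a closed embedding $X\subseteq\bA^r$, and extend $\pi$ to $\rho\colon\oY\to\bP^r$ with $\oY$ a smooth projective compactification. Then $Y=\rho^{-1}(\bA^r)$. Let $\Delta=\rho^*\{x_0=0\}$, and let $E^c$ be the closure of $E$. We arrange that $\oE=E^c+\Delta_{\rm red}$ is snc. Put
\[
\Gamma_\nu(m)=H^j\big(\oY,\omega_{\oY}(\nu\oE)\otimes\rho^*\O(m)\big).
\]
Then $G_\nu$ is the direct limit of the $\Gamma_\nu(m)$ under multiplication by $x_0$. After reduction, $C^e$ maps $H^j(\oY_s,\omega(\nu\oE)\otimes\rho^*\O(qm))$ to $\Gamma_1(m)_s$.
\end{setting}

\begin{lemma}\label{lem.bounded}
Let $u_1,\dots,u_a\in G_\nu$, with lifts $\tilde u_i\in\Gamma_\nu(m_0)$, and let $c\geq 0$ be an integer. For each $s$ choose $e\geq1$ and a submodule $J_s\subseteq(G_\nu)_s$ generated by elements $\sum P_iu_i$, where the $P_i$ are polynomials of degree at most $cp^e$. Then the family $C^e(J_s)$ is bounded.

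Moreover, for some $m_1$ its limit is generated by the images of finitely many elements of $\Gamma_1(m_1)$ whose reductions have the form $C^e(\sum\tilde P_i\tilde u_i)$, with $\tilde P_i\in k_s[x_0,\dots,x_r]$ homogeneous.
\end{lemma}
\begin{proof}
The ring $R_s$ is generated over $R_s^q$ by monomials of degree at most $rq$. So $C^e(J_s)$ is generated by elements $C^e(\sum P_iu_i)$ with $\deg P_i\leq(c+r)q$. Put $m_1=c+r+m_0$ and homogenize the $P_i$ to degree $qm_1-m_0$. The resulting elements $C^e(\sum\tilde P_i\tilde u_i)$ span a subspace of $\Gamma_1(m_1)_s$. All elements of this subspace have the stated form, because $k_s$ is perfect. Now take a basis of the limit of these subspaces.
\end{proof}

\subsection{Semistable families}\label{sec.semistable}
Let $T$ be smooth and projective of relative dimension $n$ over a base, with a relative snc divisor $D$. If $1,\dots,l-1$ are invertible, then $\Omega^\bullet_T(\log D)\to\Omega^\bullet_T(\log D)((l-1)D)$ is a quasi-isomorphism \cite[Lemma 2.10]{EV92}. The last term of the second complex is $\omega_T(lD)$. Hence each $w\in H^j(T,\omega_T(lD))$ has a \emph{class}
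\[
[w]\in\mathbb H^{n+j}(T,\Omega_T^\bullet(\log D)).
\]
Classes are compatible with increasing $l$ and with base change. In characteristic $p$ they are defined for $l\leq p$.

Now let $B$ be a smooth connected projective curve over $K$, and let $\Sigma\subseteq B$ be finite. Let $(W,D)$ be a projective snc pair of dimension $n+1$. A morphism $g\colon W\to B$ is \emph{semistable} if $(W,D)$ is relatively snc over $B\setminus\Sigma$, and $g^*\Sigma$ is reduced and contained in $D$. Write $\Omega^\bullet$ for the relative logarithmic de~Rham complex, and put
\[
\cH=R^{n+j}g_*\Omega^\bullet,\qquad \cE^b=R^{n+j-b}g_*\Omega^b,\qquad\cE=\bigoplus_b\cE^b.
\]
Let $\nabla$ be the Gauss--Manin connection and $\theta\colon\cE^b\to\cE^{b-1}\otimes\omega_B(\Sigma)$ the Kodaira--Spencer map. Note that $\cE^n\otimes\omega_B(\Sigma)=R^jg_*\omega_W(D)$. We need four standard facts.

\begin{enumerate}[(i)]
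\item All Hodge and de~Rham sheaves of $g$ are locally free, the Hodge to de~Rham spectral sequence degenerates, and $\nabla$ has nilpotent residues \cite[\S5]{SZ85}, \cite[\S7]{IKN05}.

\item Every $\theta$-stable subsheaf of $\cE$ has degree at most zero. Indeed, $\cH$ is the canonical extension of an admissible variation of mixed Hodge structure with unipotent local monodromy \cite[\S5]{SZ85}. The weight filtration makes $\cE$ an iterated extension of the Higgs bundles of pure polarizable variations, and these are polystable of degree zero \cite{Sim90}. Semistability is an open condition, so the same bound holds on $B_s$ for almost all $s$.

\item For almost all $s$, the conjugate filtration of $\cH_s$ has graded pieces $F^*\cE_s^b$, where $F$ is the absolute Frobenius of $B_s$. Its last quotient is a surjection
\[
\gamma\colon\cH_s\to F^*\cE^n_s.
\]
Indeed, semistable morphisms are of Cartier type, so \cite[Theorem 4.12]{Kato} identifies the terms of the conjugate spectral sequence with the $F^*R^ag_*\Omega^b$. By (i) and a count of ranks the differentials vanish generically. Since the terms are locally free, they vanish everywhere.

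\item Over $B_s\setminus\Sigma_s$ the conjugate filtration is horizontal, and $\nabla$ induces the canonical connection on each $F^*\cE_s^b$. The map $F^*\cE^b_s\to F^*\cE^{b-1}_s\otimes F^*\omega_{B_s}$ induced by the $p$-curvature is $\pm F^*\theta$ \cite[Theorem 3.2]{Katz}.
\end{enumerate}

Let $\eta$ be the generic point of $B_s$. An absolute form $w\in H^j(W_\eta,\omega_W(lD))$ with $l\leq p$ has a class $[w]\in\cH_\eta\otimes\omega_\eta$. Composing $\gamma$ with the Cartier operator of the curve gives an additive map
\[
\Phi\colon\cH_\eta\otimes\omega_\eta\to F^*\cE^n_\eta\otimes\omega_\eta\to\cE^n_\eta\otimes\omega_\eta.
\]

\begin{lemma}\label{lem.Phi}
We have $\Phi\circ\nabla=0$ and $\Phi([w])=C(w)$.
\end{lemma}
\begin{proof}
The first identity holds because $\gamma$ is horizontal and the Cartier operator kills exact forms. For the second, $\gamma$ is induced by the relative Cartier operator on the last term of $\Omega^\bullet$. For $l\leq p$ that operator sends top forms with poles of order $l$ to logarithmic forms, and it kills exact forms. So it extends to $\Omega^\bullet((l-1)D)$, and $\gamma([w])$ is the relative Cartier image of $w$. Finally, the absolute Cartier operator is the relative one followed by that of the base.
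\end{proof}

\section{Torsion-freeness for cokernels of Frobenius}

The first lemma is the source of the torsion-freeness.

\begin{lemma}\label{lem.saturated}
Let $g$ be semistable, and let $\cH'\subseteq\cH$ be a $\nabla$-stable subbundle defined over $K$. For almost all $s$ there is a subbundle $\cV^n\subseteq\cE^n_s$ with $\gamma(\cH'_s)=F^*\cV^n$.
\end{lemma}
\begin{proof}
The residues of $\cH'$ are nilpotent, so $\deg\cH'_s=\deg\cH'=0$. Give $\cH'_s$ the induced conjugate filtration, so that $\gr^b\cH'_s\subseteq F^*\cE^b_s$. By (iv) this subsheaf is generically stable under the canonical connection. By Cartier descent it agrees generically with $F^*\cV^b$ for a subbundle $\cV^b\subseteq\cE^b_s$. Thus $\gr^b\cH'_s\subseteq F^*\cV^b$, with cokernel of finite length.

Since $\cH'_s$ is stable under the $p$-curvature, (iv) shows that $\cV=\bigoplus\cV^b$ is $\theta$-stable. Therefore (ii) gives
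\[
0=\sum_b\deg\gr^b\cH'_s\leq p\deg\cV\leq0.
\]
Hence all the cokernels vanish. The case $b=n$ is the assertion.
\end{proof}

We will meet forms with a pole of order $p$, which do not come from characteristic zero. A Griffiths--Dwork argument replaces them by forms that do.

In Setting~\ref{set.main}, let $t\colon\oY\to\bP^1$ be a morphism that is nonconstant on every component, with generic fiber $T$. Let $h$ be a form of degree $m$ whose divisor $H$ on $\oY$ makes $\oE+H$ reduced and snc. Let $\mathcal A\subseteq\Gamma_\nu(m)$ be a finite set. Over $K$, or over $k_s$, put
\[
\cW_l=\{\,yu/h^l : u\in\mathcal A,\ y\text{ a monomial of degree }m(l-1)\,\}\subseteq H^j\big(T,\omega_{\oY}(\nu\oE+lH)\big).
\]
We take classes with respect to the divisor $(\oE+H)|_T$.

\begin{lemma}\label{lem.poles}
There is an integer $l_0$ such that, for almost all $s$, the classes of the elements of $\cW_p$ lie in the $k_s(t)$-span of the classes of the elements of $\cW_1\cup\dots\cup\cW_{l_0}$.
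\end{lemma}
\begin{proof}
Let $h_c=\sum c_\mu x^\mu$ be the universal form of degree $m$. In the space of coefficients over $K(t)$, choose an affine neighborhood $P$ of $h$ over which $\oE+\{h_c=0\}$ is relatively snc on $T\times P$. Let $M_l$ be the $\O_P$-submodule of the relative logarithmic de~Rham cohomology generated by the classes $[yu/h_c^{i}]$ with $i\leq l$. The Gauss--Manin connection over $P$ is computed by differentiating a \v Cech cocycle, and $u$ does not depend on $c$. Hence
\begin{equation}\label{eq.GM}
\nabla_{\partial/\partial c_\mu}[yu/h_c^l]=-l\,[x^\mu yu/h_c^{l+1}].
\end{equation}
The same computation is valid in characteristic $p\geq\nu$ when $l<p$.

Choose $l_0$ with $M_{l_0+1}=M_{l_0}$. This equality persists for almost all $s$, and then \eqref{eq.GM} shows that $(M_{l_0})_s$ is horizontal. By \eqref{eq.GM} and induction on $l$, it contains $[yu/h_c^l]$ for every $l\leq p$. Now specialize $h_c$ to $h$.
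\end{proof}

Here is the main theorem of the section. It is important that $J$ need only be defined over $K$, so that its reductions can be any bounded family.

\begin{theorem}\label{thm.key}
In Setting~\ref{set.main}, let $J\subseteq G_\nu$ be a submodule, and let $N\subseteq G$ be the limit of the family $C(J_s)$. Then every associated prime of $G/N$ is a center.
\end{theorem}
\begin{proof}
The limit exists by Lemma~\ref{lem.bounded}, and it commutes with localization. Suppose that $\fq\in\Ass(G/N)$ is not a center. After shrinking $X$ around $\fq$, every center strictly contains $V(\fq)$. By prime avoidance there is $t\in\fq$ that does not vanish identically on any stratum. It has a zero on each component of $Y$, so it is nonconstant on each. Choose $v\in G\setminus N$ with $tv\in N$. We will show that $v\in N$.

\smallskip\noindent\emph{Step 1: lifting the relation.}
Choose the embedding and compactification of Setting~\ref{set.main} so that $t=x_1/x_0$ and $t$ extends to a morphism $\oY\to\bP^1$. Let $T$ be its generic fiber. Lift generators of $J$ to $\tilde u_i\in\Gamma_\nu(m_0)$, and let $\tilde n_i\in\Gamma_1(m_1)$ be the elements given by Lemma~\ref{lem.bounded}.

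For $m$ large, $v$ has a lift $v'\in\Gamma_1(m-1)$ such that $x_1v'=\sum a_i\tilde n_i$ in $\Gamma_1(m)$, with $a_i$ homogeneous. Put $\tilde v=x_0v'$, so that $t\tilde v=x_1v'$ on $T$. For almost all $s$ we get
\[
t\tilde v=C\Big(\sum Q_i\tilde u_i\Big)\quad\text{on }T_s,
\]
where the $Q_i$ are forms of degree $pm-m_0$.

Choose a general form $h$ of degree $m$, with divisor $H$. By Bertini's theorem $\oE+H$ is snc. The strata of $(\oY,E^c)$ are the closures of those of $(Y,E)$, and $H$ moves in a base point free system. Hence
\begin{equation}\label{eq.nostratum}
\text{no stratum of $(\oY,E^c+H)$ is contained in $t^{-1}(0)$.}
\end{equation}
Let $\mathcal A$ consist of the products of the $\tilde u_i$ with the monomials of degree $m-m_0$. Dividing the relation by $h$ gives
\begin{equation}\label{eq.relation}
t\tilde v/h=C(w_s)\quad\text{for some $w_s$ in the $k_s$-span of $\cW_p$.}
\end{equation}
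Let $\cW=\cW_1\cup\dots\cup\cW_{l_0}$, with $l_0$ as in Lemma~\ref{lem.poles}. This is a finite set defined over $K$.

\smallskip\noindent\emph{Step 2: semistable reduction.}
By \cite{KKMS} there are a finite map $B\to\bP^1$, say of degree $d$, a semistable $g\colon(W,D)\to B$, and a morphism $\mu\colon W\to\oY$ over $\bP^1$ that identifies the generic fiber of $(W,D)$ with $(T,\oE+H)\otimes_{K(t)}K(B)$. We include the points over $t=0$ in $\Sigma$. Let $\Lambda$ be the semilocal ring of $B$ at these points, and let $z\in\Lambda$ have a simple zero at each of them. Then $dz/z$ generates $\omega_B(\Sigma)$ over $\Lambda$. We claim that
\begin{equation}\label{eq.vanish}
z^{-1}\tilde v/h\in\cE^n_\Lambda\otimes dz/z.
\end{equation}

Since $\tilde v$ is divisible by $x_0$, the element $\tilde v/h$ comes from $H^j(\oY,\omega_{\oY}(E^c+H))$. Let $P$ be a component of a fiber of $g$ over $t=0$. By \eqref{eq.nostratum}, $\mu(P)$ is not a stratum of $(\oY,E^c+H)$. So the divisorial valuation over $\oY$ induced by $P$ has positive log discrepancy for this pair. Log discrepancies are multiplied by the ramification index in a finite extension, see \cite[proof of Proposition 5.20]{KM98}. Hence pullbacks of sections of $\omega_{\oY}(E^c+H)$ have no pole along $P$. The fibers of $g$ are reduced, so $z^{-1}\mu^*$ maps $\omega_{\oY}(E^c+H)$ into $\omega_W(D)$ over $\Lambda$. This proves \eqref{eq.vanish}.

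\smallskip\noindent\emph{Step 3: dividing by $z$.}
For $w\in\cW$ write $[w]=e_w\otimes dz/z$. Let $\cH'\subseteq\cH$ be the subbundle whose generic fiber is the smallest $\nabla$-stable subspace containing all the $e_w$. Put $\partial=z\,d/dz$. Expressing a basis of $\cH'_\Lambda$ in terms of derivatives of the $e_w$, we find an integer $c$ with
\begin{equation}\label{eq.lattice}
\cH'_\Lambda\subseteq\sum_{w\in\cW}\sum_{a=0}^{c}z^{-c}\Lambda\cdot\nabla_\partial^ae_w.
\end{equation}

We now reduce, and take $s$ in a sufficiently small member of $\mathcal U$. In particular $p>\max(c,d,l_0,\nu)$, and \eqref{eq.vanish} and \eqref{eq.lattice} hold over the semilocal ring $\Lambda_s$. Let $\cV^n$ be as in Lemma~\ref{lem.saturated}.

By Lemma~\ref{lem.poles}, $[w_s]\in\cH'_\eta\otimes\omega_\eta$. So \eqref{eq.relation} and Lemma~\ref{lem.Phi} give $\tilde v/h\in\cV^n_\eta\otimes\omega_\eta$. Since $\cV^n$ is a subbundle, \eqref{eq.vanish} improves this to
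\[
z^{-1}\tilde v/h=\epsilon\otimes dz/z\quad\text{with }\epsilon\in\cV^n_{\Lambda_s}.
\]
By Lemma~\ref{lem.saturated} there is $\xi\in\cH'_{\Lambda_s}$ with $\gamma(\xi)=1\otimes\epsilon$. As $C(dz/z)=dz/z$, we have $\Phi(\xi\otimes dz/z)=z^{-1}\tilde v/h$.

Expand $\xi$ using \eqref{eq.lattice}. Modulo the image of $\nabla_\partial$ we have $\psi\nabla_\partial^ae_w\equiv((-\partial)^a\psi)e_w$, and $\partial$ preserves $z^{-c}\Lambda_s$. Lemma~\ref{lem.Phi} therefore gives $z^{-1}\tilde v/h=\sum_wC(\psi_ww)$ with $\psi_w\in z^{-c}\Lambda_s$. Multiplying by $zh$, we obtain
\begin{equation}\label{eq.upstairs}
\tilde v=\sum_{w\in\cW}C\big(z^p\psi_w\cdot h^pw\big),\qquad z^p\psi_w\in\Lambda_s.
\end{equation}

\smallskip\noindent\emph{Step 4: descent.}
Both $\tilde v$ and the $h^pw$ are defined on $T_s$. Taking the trace of \eqref{eq.upstairs} from $k_s(B_s)$ to $k_s(t)$ gives
\[
d\cdot\tilde v=\sum_wC(\varphi_w\,h^pw),\qquad\varphi_w=\Tr(z^p\psi_w)\in k_s[t]_{(t)}.
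\]
If $w=yu/h^l$, then $h^pw=h^{p-l}yu$ restricts on $Y_s$ to an element of $J_s$. Restrict the identity to $G_s\otimes_{k_s[t]}k_s(t)$ and clear the denominators of the $\varphi_w$. We find $\delta\in k_s[t]$ with $\delta(0)\neq0$, and $n_s\in N_s$, such that $\delta v-n_s$ is $k_s[t]$-torsion in $G_s$.

By Theorem~\ref{thm.kollar}, $t$ is a nonzerodivisor on $G$, hence on $G_s$. So $\delta v-n_s$ is killed by a polynomial with nonzero constant term. Thus $\delta'v\in N_s$ for some $\delta'\in k_s[t]$ with $\delta'(0)\neq0$. Since $tv\in N_s$, it follows that $v\in N_s$. This holds for almost all $s$, so $v\in N$, a contradiction.
\end{proof}

\begin{corollary}\label{cor.key}
Let $X$ be of finite type over $\bC$, let $(Y,E)$ be an snc pair, and let $\pi\colon Y\to X$ be projective. Let $J\subseteq R^j\pi_*\omega_Y(\nu E)$ be coherent, where $\nu\geq1$. For general $s$ and all $e\geq1$, every associated point of $(R^j\pi_*\omega_Y(E))_s/C^e(J_s)$ is the reduction of a center.
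\end{corollary}
\begin{proof}
We may assume that $X$ is affine. Suppose the statement fails for a dense set of $s$, with exponents $e_s$, and choose $\mathcal U$ containing this set. If $e_s=1$ for almost all $s$, apply Theorem~\ref{thm.key} to $J$. Otherwise the family $C^{e_s-1}(J_s)$ is bounded by Lemma~\ref{lem.bounded}, and we apply Theorem~\ref{thm.key} to its limit. In both cases the statement holds for almost all $s$, a contradiction.
\end{proof}

\section{Applications to $F$-injective singularities}

\subsection{The non-$F$-injective locus}

\begin{theorem}\label{thm.locus}
Let $X$ be of finite type over $\bC$. There are closed subvarieties $Z_1,\dots,Z_b\subseteq X$ such that, for general $s$, the non-$F$-injective locus of $X_s$ is a union of some of the $(Z_i)_s$.

More precisely, suppose that $X\subseteq\bA=\bA^r$ is closed of codimension at least two, with ideal $I$. Let $\pi\colon Y\to\bA$ be a log resolution of $I$ obtained by blowups over $X$, and let $E=\pi^{-1}(X)_{\rm red}$. Then for general $s$ the locus is the union of the reduction of the non-Du~Bois locus of $X$ and the reductions of some centers.
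\end{theorem}
\begin{proof}
The first statement follows from the second by taking a finite affine cover and closures. For $i\geq1$ put
\[
M^i=\Ext^i(I,\omega_\bA)=\Ext^{i+1}(\O_X,\omega_\bA),\qquad G^i_\nu=H^i(Y,\omega_Y(\nu E)).
\]
The $M^i$ are the cohomology modules of the dualizing complex of $X$. Let $C_M$ be the operator on $M^i_s$ dual to Frobenius. By local duality, the non-$F$-injective locus of $X_s$ is $\bigcup_i\Supp\big(M^i_s/C_M(M^i_s)\big)$.

The map $I\to\myR\pi_*\O_Y(-E)$ dualizes to maps $\alpha\colon G^i_1\to M^i$. By \cite{Sch07} we have $\myR\pi_*\O_E\simeq\underline\Omega^0_X$, and so $\myR\pi_*\O_Y(-E)\simeq\underline\Omega^0_{\bA,X}$. By \cite[Lemma 3.2]{MSS}, which extends a theorem of Kov\'acs and Schwede \cite{KS16} to non-reduced pairs, the dual of $I\to\underline\Omega^0_{\bA,X}$ is injective on cohomology. Thus each $\alpha$ is injective. In degree $i=0$ both sides equal $\omega_\bA$. So the non-Du~Bois locus is $\bigcup_i\Supp(M^i/\alpha G^i_1)$.

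Choose an effective divisor $D_1$ with support $E$ such that $-D_1$ is $\pi$-ample. After replacing it by a multiple, $\myR\pi_*\O_Y(-D_1)=\pi_*\O_Y(-D_1)\subseteq I$. If $\nu E\geq D_1$, we obtain a map $\myR\pi_*\O_Y(-\nu E)\to I$, with duals $\beta\colon M^i\to G^i_\nu$. For general $s$ and $e\geq1$, consider the composite
\[
I_s\to\myR\pi_*\O_{Y_s}(-E_s)\xrightarrow{F^e}F^e_*\myR\pi_*\O_{Y_s}(-\nu E_s)\to F^e_*I_s.
\]
It is a map of torsion-free sheaves that equals $F^e$ away from $X_s$, so it is $F^e$. Dualizing gives $C_M^e=\alpha\circ C^e\circ\beta$. Hence there is an exact sequence
\begin{equation}\label{eq.ses}
0\to(G^i_1)_s/C^e(\beta M^i_s)\to M^i_s/C_M^e(M^i_s)\to(M^i/\alpha G^i_1)_s\to0.
\end{equation}
By Corollary~\ref{cor.key}, the support of the first term is a union of reductions of centers. Now take $e=1$.
\end{proof}

\begin{remark}
For $e\geq1$, the module $C_M^e(M^i_s)/C_M^{e+1}(M^i_s)$ embeds in the first term of \eqref{eq.ses} for $e+1$. So its support is also a union of reductions of centers. By duality, the Hartshorne--Speiser--Lyubeznik numbers of the local rings of $X_s$ are constant along the reduction of one fixed stratification of $X$, for general $s$.
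\end{remark}

\subsection{Openness and deformation}

\begin{corollary}\label{cor.open}
Let $X$ be of finite type over $\bC$, and let $x\in X$ be any point. There is an open neighborhood $U$ of $x$ such that, for general $s$, the scheme $U_s$ is $F$-injective if and only if the reduction of $\O_{X,x}$ is. In particular, if $\O_{X,x}$ has dense $F$-injective type, then so does $U$.
\end{corollary}
\begin{proof}
Let $U$ be the complement of those $Z_i$ in Theorem~\ref{thm.locus} that do not contain $x$. Suppose that the reduction of $\O_{X,x}$ is $F$-injective. Then no $(Z_i)_s$ with $x\in Z_i$ lies in the non-$F$-injective locus, so $U_s$ is $F$-injective. The converse is clear.
\end{proof}

\begin{corollary}\label{cor.deform}
Let $H\subseteq X$ be an effective Cartier divisor of dense $F$-injective type. Then some open neighborhood of $H$ has dense $F$-injective type.
\end{corollary}
\begin{proof}
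We first repeat the argument of \cite[Theorem 5.3]{MSS} in dual form. By Theorem~\ref{thm.locus}, $H$ is Du~Bois. In particular it is reduced, so we may assume that $X$ is reduced.

Work on a member of a finite affine cover on which $H=V(f)$, and let $M$ be a cohomology module of the dualizing complex of $X$. By \cite[Theorem 3.6]{MSS}, $f$ is a nonzerodivisor on every such $M$, and $M/fM$ is the corresponding module for $H$. This remains true for general $s$, and the Cartier operator of $M_s/fM_s$ is induced by $u\mapsto C_M(f^{p-1}u)$. If $H_s$ is $F$-injective, it follows that $M_s=C_M(M_s)+fM_s$. By Nakayama's lemma, $X_s$ is then $F$-injective along $H_s$.

Let $U$ be the complement of those $Z_i$ that are disjoint from $H$. Every other $(Z_i)_s$ meets $H_s$ for general $s$. So, for general $s$, the scheme $U_s$ is $F$-injective whenever $H_s$ is.
\end{proof}

\section{Test ideals and $F$-pure thresholds}

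Let $X=\Spec R$ be smooth and connected, with $\omega_X$ generated by a form $\sigma$. For an ideal $J$ in characteristic $p$, define the ideal $C^e(J)$ by $C^e(J\sigma)=C^e(J)\sigma$. It is the smallest ideal whose $p^e$-th Frobenius power contains $J$. Following \cite{BMS08}, the test ideal is $\tau(\fa^\lambda)=C^e(\fa^{\lceil\lambda p^e\rceil})$ for $e\gg0$.

\begin{proposition}\label{prop.principal}
Work over $K$. Let $0\neq f\in R$, let $\pi\colon Y\to X$ be a log resolution of $f$, and let $E$ be the reduced divisor of $\pi^*f$. Let $J\subseteq R$ be an ideal containing $f^k$, and choose integers $0\leq a_s<p$. Then the family $C(f^{a_s}J_s)$ has a limit $N$, and every associated prime of $R/N$ is a center.
\end{proposition}
\begin{proof}
The limit exists by Lemma~\ref{lem.bounded}, applied to the pair $(X,0)$. We may assume that $f$ is not a unit.

We first reduce to the case where $a_s$ is congruent modulo $p$ to a fixed rational number, using an observation from \cite{MTW05}. The Bernstein--Sato polynomial $b$ of $f$ has rational roots \cite{Kas76}, and $-1$ is one of them. Reduce the functional equation $b(i)f^i=P(i)f^{i+1}$. Frobenius powers of ideals are stable under derivations, so $C(f^i)=C(f^{i+1})$ whenever $i\geq0$ and $b(i)\not\equiv0\pmod p$.

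If one of $a_s,\dots,a_s+k-1$ is a root of $b$ modulo $p$ for almost all $s$, the reduction is complete. Otherwise $C(f^{a_s+k})=C(f^{a_s})$ for almost all $s$. Then $C(f^{a_s}J_s)=C(f^{a_s})=C(f^{a'_s})$, where $a'_s\leq p-1$ is the first root that is at least $a_s$. In this case we replace $(a_s,J)$ by $(a'_s,R)$.

We may therefore assume that $da_s+c=pi_s$ for fixed integers $d>0$ and $c$. The integers $i_s$ are bounded, so they have a common value $i$ for almost all $s$.

Let $(Y',E')$ be a projective toroidal resolution of the normalization of the cyclic cover $z^d=f$ of $Y$, where $E'$ is the reduced preimage of $E$. The cover is \'etale outside $E$, and each stratum of $(Y',E')$ maps onto a stratum of $(Y,E)$. Put $G'=H^0(Y',\omega_{Y'}(E'))$. For some $\nu$, the $R$-module $z^{-c}J\sigma$ is contained in $H^0(Y',\omega_{Y'}(\nu E'))$. Moreover
\[
C(z^{-c}J_s\sigma)=C(z^{-pi}f^{a_s}J_s\sigma)=z^{-i}N_s\sigma.
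\]
By Theorem~\ref{thm.key}, the associated primes of $G'/z^{-i}N\sigma$ are centers.

Let $\fb=\{x\in R: z^{-i}x\sigma\in G'\}$. Then $N\subseteq\fb$, and $\fb/N$ embeds in $G'/z^{-i}N\sigma$. The ideal $\fb$ is defined by lower bounds on the orders of vanishing along the components of $E'$. So the associated primes of $R/\fb$ are images of such components, hence centers. The result follows.
\end{proof}

\begin{theorem}\label{thm.test}
Let $\fa\neq0$ be an ideal sheaf on a smooth complex variety $X$, let $\pi\colon Y\to X$ be a log resolution, and let $E$ be the reduced divisor of $\fa\O_Y$. For general $s$ and every real $\lambda\geq0$, each associated point of $\O_{X_s}/\tau(\fa_s^\lambda)$ is the reduction of a center.
\end{theorem}
\begin{proof}
We may assume that $X=\Spec R$, that $\omega_X$ is trivial, and that $\fa=(f_1,\dots,f_r)$. Fix $\mathcal U$ and arbitrary exponents $\lambda_s$. As in Corollary~\ref{cor.key}, it suffices to prove the statement for $\tau(\fa_s^{\lambda_s})$ for almost all $s$.

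The definition gives $\tau(\fa^\lambda)=C(\tau(\fa^{p\lambda}))$ and $\fa^{\lceil\lambda\rceil}\subseteq\tau(\fa^\lambda)$. Skoda's theorem gives $\tau(\fa^{\lambda+1})=\fa\,\tau(\fa^\lambda)$ for $\lambda\geq r$ \cite[Proposition 2.25]{BMS08}. By Lemma~\ref{lem.bounded}, test ideals with bounded exponents form bounded families.

Suppose first that $\lambda_s<m$ for a fixed integer $m$. Write $p\lambda_s=ma_s+\lambda'_s$, where $a_s$ is an integer with $0\leq a_s<p$, where $0\leq\lambda'_s\leq m+r$, and where either $a_s=0$ or $\lambda'_s\geq r$. Let $J\supseteq\fa^{m+r}$ be the limit of the $\tau(\fa_s^{\lambda'_s})$. Then
\[
\tau(\fa_s^{\lambda_s})=C(\fa_s^{ma_s}J_s).
\]
Introduce variables $y_{li}$ and put $f=\prod_{l=1}^m\big(\sum_{i=1}^ry_{li}f_i\big)\in R[y]$. Since $a_s<p$, the multinomial coefficients occurring in $f^{a_s}$ are units, and every $y_{li}$ occurs with exponent less than $p$. Thus the coefficients of $f^{a_s}$ generate $\fa_s^{ma_s}$, and its monomials belong to the monomial basis of $k_s[y]$ over $k_s[y^p]$. It follows that
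\[
C\big(f^{a_s}J_s[y]\big)=\tau(\fa_s^{\lambda_s})[y].
\]
On $Y\times\bA^{mr}$, the zero set of $f$ consists of $E\times\bA^{mr}$ and $m$ transversal hyperplane subbundles. This divisor is snc, and its strata are vector bundles over strata of $(Y,E)$. Also $J[y]$ contains a power of $f$. So Proposition~\ref{prop.principal} proves the statement for bounded exponents.

It remains to treat the case where $\lambda_s\geq r$ for almost all $s$. Write $\lambda_s=b_s+\lambda'_s$, with $b_s$ an integer and $r\leq\lambda'_s<r+1$, and let $J$ be the limit of the $\tau(\fa_s^{\lambda'_s})$. For each fixed $b\geq0$, the ideal $\fa^bJ$ is a limit of test ideals with bounded exponents. Hence the associated primes of $R/\fa^bJ$ are centers. So are the associated primes over $R$ of
\[
Q=\bigoplus_{b\geq0}\fa^bJ/\fa^{b+1}J.
\]
The module $Q$ is finitely generated over the Rees algebra of $\fa$, and its associated primes over $R$ are the contractions of its associated primes over that algebra. Therefore the formation of $Q$ and of these primes commutes with reduction for almost all $s$. Since $\tau(\fa_s^{\lambda_s})=\fa_s^{b_s}J_s$ and
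\[
\Ass(R_s/\fa_s^{b_s}J_s)\subseteq\Ass(R_s/J_s)\cup\Ass_{R_s}(Q_s),
\]
the proof is complete.
\end{proof}

\begin{corollary}\label{cor.fpt}
For general $s$ and every $x\in V(\fa_s)$, the threshold $\fpt_x(\fa_s)$ is the minimum of the $F$-pure thresholds of $\fa_s$ at the generic points of the reductions of centers that contain $x$. In particular, for a given $s$ it depends only on which centers contain $x$.
\end{corollary}
\begin{proof}
We have $\fpt_x(\fa_s)=\inf\{\lambda: x\in V(\tau(\fa_s^\lambda))\}$. By Theorem~\ref{thm.test}, each $V(\tau(\fa_s^\lambda))$ is a union of reductions of centers.
\end{proof}

\begin{thebibliography}{MTW05}
\bibitem[Amb03]{Amb03} F.~Ambro, \emph{Quasi-log varieties}, Proc. Steklov Inst. Math. 240 (2003).
\bibitem[BST17]{BST17} B.~Bhatt, K.~Schwede and S.~Takagi, \emph{The weak ordinarity conjecture and $F$-singularities}, Adv. Stud. Pure Math. 74 (2017).
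\bibitem[BMS08]{BMS08} M.~Blickle, M.~Musta\c t\u a and K.~Smith, \emph{Discreteness and rationality of $F$-thresholds}, Michigan Math. J. 57 (2008).
\bibitem[BMS09]{BMS09} M.~Blickle, M.~Musta\c t\u a and K.~Smith, \emph{$F$-thresholds of hypersurfaces}, Trans. Amer. Math. Soc. 361 (2009).
\bibitem[DS17]{DS17} O.~Das and K.~Schwede, \emph{The $F$-different and a canonical bundle formula}, arXiv:1508.07295.
\bibitem[DW26]{DW26} B.~Dirks and J.~Witaszek, \emph{$F$-nilpotence and Hodge filtrations beyond isolated singularities}, arXiv:2609.07804.
\bibitem[EGA]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV$_3$}, Publ. Math. IH\'ES 28 (1966).
\bibitem[EV92]{EV92} H.~Esnault and E.~Viehweg, \emph{Lectures on vanishing theorems}, Birkh\"auser, 1992.
\bibitem[Fuj11]{Fuj11} O.~Fujino, \emph{Fundamental theorems for the log minimal model program}, Publ. RIMS 47 (2011).
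\bibitem[FT13]{FT13} O.~Fujino and S.~Takagi, \emph{On the $F$-purity of isolated log canonical singularities}, Compos. Math. 149 (2013).
\bibitem[Har98]{Har98} N.~Hara, \emph{A characterization of rational singularities in terms of injectivity of Frobenius maps}, Amer. J. Math. 120 (1998).
\bibitem[HY03]{HY03} N.~Hara and K.~Yoshida, \emph{A generalization of tight closure and multiplier ideals}, Trans. Amer. Math. Soc. 355 (2003).
\bibitem[IKN05]{IKN05} L.~Illusie, K.~Kato and C.~Nakayama, \emph{Quasi-unipotent logarithmic Riemann--Hilbert correspondences}, J. Math. Sci. Univ. Tokyo 12 (2005).
\bibitem[Kas76]{Kas76} M.~Kashiwara, \emph{$B$-functions and holonomic systems}, Invent. Math. 38 (1976).
\bibitem[Kat89]{Kato} K.~Kato, \emph{Logarithmic structures of Fontaine--Illusie}, in Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.
\bibitem[Kat72]{Katz} N.~Katz, \emph{Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. 18 (1972).
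\bibitem[KKMS]{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford and B.~Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, 1973.
\bibitem[Kol86]{Kol86} J.~Koll\'ar, \emph{Higher direct images of dualizing sheaves I}, Ann. of Math. 123 (1986).
\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem[KS16]{KS16} S.~Kov\'acs and K.~Schwede, \emph{Inversion of adjunction for rational and Du Bois pairs}, Algebra Number Theory 10 (2016).
\bibitem[MSS]{MSS} L.~Ma, K.~Schwede and K.~Shimomoto, \emph{Local cohomology of Du Bois singularities and applications to families}, arXiv preprint, 2016.
\bibitem[MS97]{MS97} V.~Mehta and V.~Srinivas, \emph{A characterization of rational singularities}, Asian J. Math. 1 (1997).
\bibitem[MuS11]{MuS11} M.~Musta\c t\u a and V.~Srinivas, \emph{Ordinary varieties and the comparison between multiplier ideals and test ideals}, Nagoya Math. J. 204 (2011).
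\bibitem[MTW05]{MTW05} M.~Musta\c t\u a, S.~Takagi and K.-i.~Watanabe, \emph{$F$-thresholds and Bernstein--Sato polynomials}, European Congress of Mathematics, EMS, 2005.
\bibitem[Ogu01]{Ogu01} A.~Ogus, \emph{On the Hasse locus of a Calabi--Yau family}, Math. Res. Lett. 8 (2001).
\bibitem[OV07]{OV07} A.~Ogus and V.~Vologodsky, \emph{Nonabelian Hodge theory in characteristic $p$}, Publ. Math. IH\'ES 106 (2007).
\bibitem[Sch07]{Sch07} K.~Schwede, \emph{A simple characterization of Du Bois singularities}, Compos. Math. 143 (2007).
\bibitem[Sch09]{Sch09} K.~Schwede, \emph{$F$-injective singularities are Du Bois}, Amer. J. Math. 131 (2009).
\bibitem[SS26]{SS26} K.~Schwede and A.~Simpson, \emph{$F$-injectivity does not deform}, arXiv:2608.15470.
\bibitem[SZZ]{SZZ} M.~Sheng, J.~Zhang and K.~Zuo, \emph{Higgs bundles over the good reduction of a quaternionic Shimura curve}, arXiv:1002.3296.
\bibitem[Sim90]{Sim90} C.~Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. 3 (1990).
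\bibitem[Smi97]{Smi97} K.~Smith, \emph{$F$-rational rings have rational singularities}, Amer. J. Math. 119 (1997).
\bibitem[SZ85]{SZ85} J.~Steenbrink and S.~Zucker, \emph{Variation of mixed Hodge structure I}, Invent. Math. 80 (1985).
\end{thebibliography}
\end{document}
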